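\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Zeros of hyperelliptic integrals]{On the exact number of zeros of hyperelliptic Abelian integrals around an outermost center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Abelian integrals for the Hamiltonians $H=y^2/2+P(x)$ whose critical points are real and simple. Petrov found the exact number of their zeros for $\deg P=3$. We prove, for $P$ of any degree, that along the ovals around an outermost center the integrals of the forms of bounded weighted degree constitute a Chebyshev space. This gives the exact number of zeros in every weighted degree. For these ovals it also answers, in every genus, Arnold's question on integrals of the first kind. As a consequence, the period annulus and its center have cyclicity $n-[(n+1)/\deg P]$ under Li\'enard perturbations of degree $n$.
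\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The subject of this paper is the number of limit cycles which a polynomial perturbation can produce from a period annulus of a Newtonian system. Let $P$ be a real polynomial of degree $m+1\ge3$, put $H=y^2/2+P(x)$, and consider
\begin{equation}\label{sys}
\dot x=y+\epsilon X(x,y),\qquad \dot y=-P'(x)+\epsilon Y(x,y),
\end{equation}
where $X$ and $Y$ are real polynomials. Let $\delta(h)\subset\{H=h\}$ be a continuous family of ovals, oriented clockwise. To first order in $\epsilon$, the limit cycles of \eqref{sys} correspond to the zeros of the Abelian integral
\begin{equation}\label{I}
I(h)=\oint_{\delta(h)}\omega,\qquad \omega=Y\,dx-X\,dy.
\end{equation}
The infinitesimal 16th Hilbert problem asks for the maximal number of these zeros. A space of functions of dimension $d$ is called \emph{Chebyshev} if its nonzero elements have at most $d-1$ zeros. This is the smallest bound that such a space can have. Zeros are always counted with multiplicity.

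Explicit bounds for arbitrary Hamiltonians were obtained in \cite{BNY,BD}, and earlier, for hyperelliptic Hamiltonians with real critical values, in \cite{NY}. They are far larger than the dimension. Exact bounds are known mainly when the level curves have genus one. For $m=2$, Petrov \cite{P1} proved the Chebyshev property in every degree. For $m=3$ see \cite{P2,ZZ,DL,L}. Another family of genus one is formed by the quadratic centers $Q_4$. There the bound eight of Gavrilov and Iliev \cite{GI2} was lowered to five by Zhao \cite{Z}, and recently to the exact value three by Meng and Zhao \cite{MZ}.

Much less is known when the genus $g=[m/2]$ is at least two. Put
\[
J_i(h)=\oint_{\delta(h)}\frac{x^i\,dx}{y},\qquad i\ge0.
\]
Arnold \cite{A} asked whether the integrals of the first kind $J_0,\dots,J_{g-1}$ span a Chebyshev space. Givental \cite{Gi} proved a related non-oscillation theorem for Lagrangian planes. Gavrilov and Iliev \cite{GI1} showed that some ovals give at least $[3g/2]-1$ zeros. For $g=2$ they also found a class of ovals, called exceptional, on which the answer is positive; see also \cite{WWX}. The criteria of \cite{GMV,MV,LX} have settled many further spaces of small dimension, each by a separate computation. To our knowledge, no exact bound valid in all degrees was known for an open set of Hamiltonians of genus $g\ge2$.

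We obtain such a bound in every genus. Our standing assumption is
\begin{itemize}
\item[(A)] $P$ is monic of degree $m+1\ge3$, and $P'$ has $m$ real simple zeros $a_1>a_2>\dots>a_m$.
\end{itemize}
Put $c_j=P(a_j)$. No condition is imposed on these critical values. From now on $\delta(h)$, $h\in(c_1,c_2)$, is the oval around the center $(a_1,0)$. These ovals end at a homoclinic loop to the saddle $(a_2,0)$. Up to a linear change of $x$, this covers every center which is the leftmost or the rightmost singular point.

Give $x$ and $dx$ the weight $1$, and give $y$ and $dy$ the weight $(m+1)/2$, so that $y^2$ and $x^{m+1}$ have the same weight.

\begin{theorem}\label{t1}
Assume {\rm(A)} and let $N\ge1$ be an integer. If all monomials of $\omega$ have weight at most $N+(m+1)/2$, then the integral \eqref{I} either vanishes identically or has at most
\[
N-1-\left[\frac{N}{m+1}\right]
\]
zeros in $(c_1,c_2)$. For every $P$ this bound is attained, with simple zeros at arbitrarily prescribed points, by a form $f(x)y\,dx$ with $\deg f\le N-1$.
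\end{theorem}

We deduce this from a statement in the complex domain.

\begin{theorem}\label{t2}
Assume {\rm(A)}. Then the $J_i$ continue analytically to $\C\setminus[c_2,\infty)$. Let $n_1\ge n_2\ge\dots\ge n_m\ge0$ be integers, and let $p_1,\dots,p_m$ be real polynomials, not all zero, with $\deg p_r<n_r$. Then
\[
p_1(h)J_0(h)+p_2(h)J_1(h)+\dots+p_m(h)J_{m-1}(h)
\]
has at most $n_1+\dots+n_m-1$ zeros in $\C\setminus[c_2,\infty)$.
\end{theorem}

Here $n_r=0$ means $p_r=0$. Taking $n_r\in\{0,1\}$ we obtain the following answer to Arnold's question. Its case $g=2$ should be credited to \cite{GI1}.

\begin{corollary}\label{c3}
Assume {\rm(A)}. For each $k\le m$ the real span of $J_0,\dots,J_{k-1}$ is a Chebyshev space of dimension $k$. In particular, a nontrivial integral of the first kind has at most $g-1$ zeros.
\end{corollary}

The next corollary concerns the ordinary degree and limit cycles.

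\begin{corollary}\label{c4}
Assume {\rm(A)} and let $n\ge1$.
\begin{itemize}
\item[(a)] Let $Z$ be the maximal number of isolated zeros of \eqref{I} in $(c_1,c_2)$ for $\deg X,\deg Y\le n$, and put $b=n-1+(m-2)[(n-1)/2]$. Then
\[
b-\left[(m-2)^2/4\right]\le Z\le b.
\]
\item[(b)] Let $K$ be a compact subset of the open region bounded by the homoclinic loop. If $f$ is a sufficiently small polynomial with $\deg f\le n$, then the Li\'enard equation
\begin{equation}\label{lien}
\ddot x+P'(x)=f(x)\dot x
\end{equation}
has at most $n-[(n+1)/(m+1)]$ limit cycles in $K$. If $K$ contains a neighborhood of an oval $\delta(h)$, this number is attained by arbitrarily small $f$.
\end{itemize}
\end{corollary}

Section 2 recalls the reduction used in \cite{Z} and gives a similar step that can be iterated. In Section 3 we introduce the determinants of periods on which the iteration rests, and Section 4 describes their behavior near the real axis and at infinity. The results above are proved in Section 5. Section 6 contains some comments.

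\section{A sketch of the reduction and of its iteration}

Our reduction resembles one in \cite{Z}, which builds on \cite{GI2}. In that paper linear differential operators turn the generating function of $Q_4$ into a combination of two elliptic integrals with polynomial coefficients. Division by a period without zeros gives a function $p+qw$, where $p$ is quadratic, $q$ is linear and $w$ is a ratio of periods. Three differentiations remove $p$. The zeros of what remains are controlled by the signs of the derivatives of $w$, which are found from a Riccati equation.

Thus one step consists of dividing by a function without zeros and removing a polynomial. It costs as many zeros as the polynomial has coefficients. We shall make up to $m-1$ such steps, and the divisor in the $k$th step will be a $k\times k$ determinant of periods. For general $m$ there is no scalar Riccati equation, so we read the required signs from the jump across a cut.

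Let $\HH$ be the upper half-plane, and write $G^\pm(h)=G(h\pm i0)$ for real $h$. Let $\Delta\subset\R$ be a closed half-line, $n\ge0$ an integer and $\theta>0$. Suppose that
\begin{equation}\label{class}
\begin{gathered}
G\text{ is holomorphic in }\C\setminus\Delta,\qquad G(\bar h)=\overline{G(h)},\\
G|_{\HH}\text{ extends continuously to }\overline\HH,\qquad G(h)=O(|h|^{n-\theta})\text{ as }h\to\infty.
\end{gathered}
\end{equation}
Cauchy's formula gives
\begin{equation}\label{cauchy}
G^{(k)}(h)=\frac{k!}{\pi}\int_\Delta\frac{\im G^+(t)}{(t-h)^{k+1}}\,dt,\qquad k\ge n.
\end{equation}
So $\im G^+$ carries what is left of $G$ after $n$ differentiations. One step of the reduction now takes the following form. It is a standard argument in the theory of Nikishin systems \cite{N,FL}, and is close to Petrov's use of the argument principle \cite{P1}.

\begin{lemma}\label{l5}
Let $G$ satisfy \eqref{class}. Suppose that $\im G^+=\gamma R$ in the interior of $\Delta$, where $\gamma$ and $R$ are real and continuous, $\gamma$ has no zeros, and $R$ vanishes at no more than $z$ points. Then $G$ has at most $n+z$ zeros in $\C\setminus\Delta$.
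\end{lemma}

\begin{proof}
Otherwise there is a real polynomial $u$ with $\deg u>n+z$ and no zeros on $\Delta$ such that $G/u$ is holomorphic in $\C\setminus\Delta$. Choose a nonzero real polynomial $v$ with $\deg v\le z$ such that $vR$ does not change sign in the interior of $\Delta$. Since $Gv/u=O(|h|^{-1-\theta})$, Cauchy's theorem gives
\[
\int_\Delta\frac{\gamma Rv}{u}\,dt=0.
\]
The integrand does not change sign and has finitely many zeros, which is a contradiction.
\end{proof}

Most of the work below goes into proving that the divisors have no zeros. We do this by deforming the exponent of $h-P(x)$ in the integrands from $-1/2$ to $-1$, where the determinants become algebraic.

\section{Some preliminary results}

For $1\le j\le m$ put $\sigma_j=(-1)^{j-1}$ and
\[
\Delta_j=\{h\in\R:\sigma_j(h-c_j)\le0\},
\]
and put $\Delta_0=\Delta_{m+1}=\emptyset$. Thus $\Delta_j=(-\infty,c_j]$ if $a_j$ is a minimum of $P$, and $\Delta_j=[c_j,\infty)$ if it is a maximum. Since $c_1<c_2>c_3<\cdots$, we have
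\begin{equation}\label{disj}
\Delta_j\cap\Delta_{j+1}=\emptyset.
\end{equation}
Put also $a_0=+\infty$, $a_{m+1}=-\infty$ and $\zeta=e^{2\pi i/(m+1)}$. All powers and logarithms are principal branches.

The first lemma is classical; compare \cite{EY}.

\begin{lemma}\label{l6}
The inverse of $P$ on $(a_{j+1},a_j)$, $0\le j\le m$, extends to a holomorphic function $x_j$ in $\C\setminus(\Delta_j\cup\Delta_{j+1})$, continuous up to the real axis from each side. The functions $x_0,\dots,x_m$ are all the roots of $P(x)=h$, and the following hold.
\begin{itemize}
\item[(i)] $(-1)^j\im x_j>0$ in $\HH$.
\item[(ii)] On $\Delta_j$ we have $x_{j-1}^\pm=x_j^\mp$. These values are non-real for $h\ne c_j$, and equal $a_j$ for $h=c_j$.
\item[(iii)] $x_j=\zeta_jh^{1/(m+1)}+O(1)$ as $h\to\infty$ in $\overline\HH$, where $\zeta_0,\zeta_1,\zeta_2,\dots$ is the sequence $1,\zeta^{-1},\zeta,\zeta^{-2},\zeta^2,\dots$.
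\end{itemize}
\end{lemma}

\begin{proof}
The polynomial $P$ has no critical points in $\HH$. Hence $\{x\in\HH:\im P(x)=0\}$ is a union of disjoint smooth curves on which $P$ is strictly monotone. These curves have one end at each $a_j$ and $m$ ends at infinity, in the directions $j\pi/(m+1)$. By the maximum principle no curve has both ends on the real axis. So there are exactly $m$ curves. The $j$th one joins $a_j$ to infinity in the direction $j\pi/(m+1)$, and $P$ maps it onto $\Delta_j\setminus\{c_j\}$.

The curves cut $\HH$ into $m+1$ domains. The domain adjacent to $(a_{j+1},a_j)$ is mapped conformally onto $(-1)^j\HH$. All assertions follow by reflection in the real axis.
\end{proof}

For a polynomial $q$ and $0\le k\le m$, let
\[
q_{[k]}(h)=q[x_0(h),\dots,x_k(h)]
\]
be the divided difference of $q$. It is a symmetric polynomial in $x_0,\dots,x_k$. By (ii), these roots are only permuted when $h$ crosses $\R\setminus\Delta_{k+1}$. Therefore $q_{[k]}$ is holomorphic in $\C\setminus\Delta_{k+1}$.

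For $0\le r\le m$, let $\mathcal Q_r$ be the set of polynomials $\prod_{i=1}^r(x-b_i)$ with real $b_i\le a_i$.

\begin{lemma}\label{l7}
If $q\in\mathcal Q_r$ and $0\le k\le r$, then $q_{[k]}$ has no zeros in $\C\setminus\Delta_{k+1}$.
\end{lemma}

\begin{proof}
We prove by induction on $r$ that
\begin{equation}\label{pos}
q_{[k]}>0\ \text{ on }\R\setminus\Delta_{k+1},\qquad
\sigma_{k+1}\im q_{[k]}>0\ \text{ in }\HH\ \text{ if }k<r.
\end{equation}
For $k=r$ we have $q_{[r]}=1$. This also settles the case $r=0$.

Put $\pi_s=\prod_{i\le s}(x-a_i)$. The identity
\[
(x-b)\pi_s=\pi_{s+1}+(a_{s+1}-b)\pi_s
\]
shows that each $q\in\mathcal Q_r$ equals $\pi_r$ plus a nonnegative combination of $\pi_0,\dots,\pi_{r-1}$. Moreover $(\pi_s)_{[k]}=0$ for $s<k$. So it suffices to treat $q=\pi_r$, and we do this by descending induction on $k$.

Let $k<r$ and $h\in\Delta_{k+1}$. Then $h\notin\Delta_k$, so the collection $x_0,\dots,x_{k-1}$ is the same on both sides of the real axis, while $x_k^-=x_{k+1}^+$. The recursion for divided differences gives
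\[
\im q_{[k]}^+=q_{[k+1]}\,\im x_k^+ .
\]
Here $q_{[k+1]}>0$ by \eqref{disj} and the induction on $k$. Thus the harmonic function $\sigma_{k+1}\im q_{[k]}$ is nonnegative on $\R$ and positive in the interior of $\Delta_{k+1}$. It is $O(|h|^{(r-k)/(m+1)})=o(|h|)$ at infinity. By the Phragm\'en--Lindel\"of principle it is positive in $\HH$.

It follows that $\sigma_{k+1}q_{[k]}$ is strictly increasing on $\R\setminus\Delta_{k+1}$. Hence $q_{[k]}>q_{[k]}(c_{k+1})$ there. At $h=c_{k+1}$ we have $x_k=a_{k+1}$, which is a root of $q$. If $k=0$, then $q_{[0]}(c_1)=0$. If $k\ge1$, then
\[
q_{[k]}(c_{k+1})=\tilde q_{[k-1]}(c_{k+1}),\qquad \tilde q=q/(x-a_{k+1})\in\mathcal Q_{r-1}.
\]
This number is positive by the induction on $r$, because $c_{k+1}\notin\Delta_k$. This proves \eqref{pos}.
\end{proof}

We now introduce the periods. For a real polynomial $f$ and $1\le j\le m$ put
\[
\psi_j(f;u)=\frac{f(x_{j-1}(u))}{P'(x_{j-1}(u))}-\frac{f(x_j(u))}{P'(x_j(u))},\qquad
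\chi_j(f;u)=\bigl(\sigma_j(u-c_j)\bigr)^{1/2}\psi_j(f;u).
\]
Both factors of $\chi_j$ change sign across $\Delta_j$, and $\chi_j$ is bounded near $c_j$. Hence $\chi_j$ is holomorphic in
\[
\Omega_j=\C\setminus(\Delta_{j-1}\cup\Delta_{j+1}),
\]
and it is real on $\Omega_j\cap\R$. At the endpoints $c_l$, $l=j\pm1$, of the cuts it is $O(|u-c_l|^{-1/2})$.

For $0<\nu\le1/2$ let $\mu_\nu$ be the probability measure on $[0,1]$ with density
\[
t^{-1/2}(1-t)^{\nu-1}/B(1/2,\nu),
\]
and let $\mu_0$ be the unit mass at $t=1$. This family is weakly continuous for $\nu\in[0,1/2]$. Since $\Omega_j$ is star-shaped with respect to $c_j$, we can define
\begin{equation}\label{Phi}
\Phi_j(f)=\Phi_j(f;h,\nu)=\int_0^1\chi_j\bigl(f;c_j+t(h-c_j)\bigr)\,d\mu_\nu(t),\qquad h\in\Omega_j.
\end{equation}
This function is linear in $f$, holomorphic in $h$ and continuous in $(h,\nu)$. Expanding $P$ at $a_j$ gives
\begin{equation}\label{value}
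\Phi_j(f;c_j,\nu)=\chi_j(f;c_j)=\sigma_j\sqrt{2/|P''(a_j)|}\;f(a_j).
\end{equation}
For $\nu=1/2$ and $h\in(c_1,c_2)$, the substitution $P(x)=c_1+t(h-c_1)$ gives
\begin{equation}\label{JPhi}
\oint_{\delta(h)}\frac{f(x)\,dx}{y}=\sqrt2\int_{x_1(h)}^{x_0(h)}\frac{f(x)\,dx}{\sqrt{h-P(x)}}=\sqrt2\,\pi\,\Phi_1(f;h,1/2).
\end{equation}
This continues the $J_i$ to $\Omega_1=\C\setminus[c_2,\infty)$.

Finally, put $\Lambda_0=1$ and, for non-real $h$ and $1\le k\le m$,
\[
\Lambda_k(f_1,\dots,f_k)=\det\bigl(\Phi_j(f_i)\bigr)_{1\le j,i\le k}.
\]

\section{Asymptotic expansions for the periods and their determinants}

The singularities on the real axis are described by the functions
\[
E_\nu(z)=\frac{z^{\nu-1/2}-1}{2\cos\pi\nu}\quad(0\le\nu<1/2),\qquad E_{1/2}(z)=-\frac{\log z}{2\pi}.
\]
They depend continuously on $\nu$, and $E_\nu^+-E_\nu^-=-i|z|^{\nu-1/2}$ for $z<0$. Uniformly in $\nu$ and for small $|z|$, we have
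\[
C^{-1}\log(1/|z|)\le|E_\nu(z)|\le C|z|^{-3/4}.
\]
For $|l-j|=1$ put
\[
\tau_{jl}(h)=-\bigl(\sigma_j(h-c_j)\bigr)^{1/2-\nu}E_\nu\bigl(\sigma_l(h-c_l)\bigr).
\]
Then
\begin{equation}\label{tau}
\begin{gathered}
\im\tau_{jl}^+=\tfrac12\sigma_l|h-c_j|^{1/2-\nu}|h-c_l|^{\nu-1/2}\ne0\quad\text{on }\Delta_l\setminus\{c_l\},\\
|\tau_{jl}(h)|\to\infty\quad\text{as }h\to c_l,\text{ uniformly in }\nu.
\end{gathered}
\end{equation}
The next lemma is a version of the Picard--Lefschetz formula with control of the parameter $\nu$.

\begin{lemma}\label{l8}
Let $h_0\in\R$ and $L=\{l:h_0\in\Delta_l\}$. There is a disc $\mathcal D$ centered at $h_0$ such that
\begin{equation}\label{local}
\Phi_j(f)=A_j(f)+\sum_{l\in L,\ |l-j|=1}\tau_{jl}\,A_l(f)\qquad\text{in }\mathcal D\setminus\R.
\end{equation}
Here the $A_j(f)$ are linear in $f$, holomorphic in $\mathcal D$, real on $\mathcal D\cap\R$, and continuous in $(h,\nu)\in\mathcal D\times[0,1/2]$. For $l\in L$ we have $A_l=\Phi_l$.
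\end{lemma}

\begin{proof}
Take $\mathcal D$ so small that it contains no critical value other than $h_0$ and meets no $\Delta_l$ with $l\notin L$. If $j\pm1\notin L$, then $\mathcal D\subset\Omega_j$ and we put $A_j=\Phi_j$. By \eqref{disj} this applies to every $j\in L$. It remains to treat an index $j\notin L$, for which we define $A_j$ by \eqref{local}.

For real non-critical $u\notin\Delta_j$, Lemma \ref{l6}(ii) gives
\[
\psi_j^+-\psi_j^-=-\sum\psi_l^+=i\sum\sigma_l|u-c_l|^{-1/2}\chi_l(f;u),
\]
where the sums are over those $l=j\pm1$ for which $u\in\Delta_l$. Let $h\in\mathcal D\cap\R$, $h\ne h_0$, and let $\nu>0$. The singularities of $\chi_j$ are uniformly integrable, so $\Phi_j$ is continuous up to $h$ from each side, and
\[
\Phi_j^\pm(h)=\frac{|h-c_j|^{1/2-\nu}}{B(1/2,\nu)}\int_{[c_j,h]}\psi_j^\pm(u)\,|h-u|^{\nu-1}\,|du|.
\]
If $h\in\Delta_l$, then $[c_j,h]\cap\Delta_l=[c_l,h]$. Substituting $u=c_l+t(h-c_l)$ on this segment, we get
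\[
\Phi_j^+-\Phi_j^-=i\sum_{l=j\pm1,\ h\in\Delta_l}\sigma_l\,|h-c_j|^{1/2-\nu}|h-c_l|^{\nu-1/2}\,\Phi_l(h).
\]
For $\nu=0$ this formula follows directly from the jump of $\psi_j$. By \eqref{tau}, $A_j$ has no jump, so it is holomorphic in $\mathcal D\setminus\{h_0\}$.

The distance from $c_{j\pm1}$ to the segment $[c_j,h]$ is at least a constant times $|\im h|$. Therefore $|A_j|\le C|\im h|^{-3/4}$, uniformly in $\nu$. The mean value inequality on discs of radius $|h-h_0|/2$ yields $A_j=O(|h-h_0|^{-3/4})$, so the singularity at $h_0$ is removable. The same inequality then bounds $A_j$ uniformly in $\nu$ on compact subsets of $\mathcal D$. Since $A_j$ is continuous in $\nu$ off the real axis, Vitali's theorem gives continuity everywhere. Reality follows from $A_j(\bar h)=\overline{A_j(h)}$.
\end{proof}

\begin{corollary}\label{c9}
The following statements hold.
\begin{itemize}
\item[(i)] $\Lambda_k(f_1,\dots,f_k)$ is holomorphic in $\C\setminus\Delta_{k+1}$, real on $\R\setminus\Delta_{k+1}$, and continuous in $(h,\nu)$.
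\item[(ii)] Near a point of $\Delta_{k+1}$ we have
\[
\Lambda_k=S+\tau T,\qquad \tau=\tau_{k,k+1},
\]
where $S$ and $T$ are the determinants with rows $A_1,\dots,A_{k-1},A_k$ and $A_1,\dots,A_{k-1},A_{k+1}$, respectively. For $\mathbf f=(f_1,\dots,f_{k-1})$ and any polynomials $u,v$,
\begin{equation}\label{syl}
S(\mathbf f,u)\,T(\mathbf f,v)-S(\mathbf f,v)\,T(\mathbf f,u)=\Lambda_{k-1}(\mathbf f)\,\Lambda_{k+1}(\mathbf f,u,v).
\end{equation}
\end{itemize}
\end{corollary}

\begin{proof}
In \eqref{local} the terms with $l\le k$ are multiples of rows of $\Lambda_k$, so they can be removed by row operations. If $k+1\notin L$, only the rows $A_1,\dots,A_k$ remain, which gives (i). If $k+1\in L$, the last row becomes $A_k+\tau A_{k+1}$. In this case $k,k+2\notin L$. Hence $\Lambda_{k-1}$ and $\Lambda_{k+1}$ are the determinants with rows $A_1,\dots,A_{k-1}$ and $A_1,\dots,A_{k+1}$, and \eqref{syl} is Sylvester's determinant identity.
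\end{proof}

\begin{lemma}\label{l10}
Let $h\to\infty$ in $\overline\HH$. The following expansions are uniform in $\nu$.
\begin{itemize}
\item[(i)] If $f$ is monic of degree $r-1\ge0$, then
\[
\Phi_j(f)=\kappa_j\,\beta_r(\nu)\bigl(\zeta_{j-1}^r-\zeta_j^r+o(1)\bigr)h^{r/(m+1)-1/2},
\]
where $\kappa_j\ne0$ is a constant and $\beta_r$ is continuous and positive on $[0,1/2]$.
\item[(ii)] If $f_i$ is monic of degree $r_i-1$, and $r_1,\dots,r_k$ are distinct elements of $\{1,\dots,m\}$, then
\[
\Lambda_k(f_1,\dots,f_k)=\bigl(C(\nu)+o(1)\bigr)h^{(r_1+\dots+r_k)/(m+1)-k/2},
\]
where $C(\nu)$ is continuous and has no zeros.
\end{itemize}
\end{lemma}

\begin{proof}
Put $e=r/(m+1)-1/2$, so that $e>-1/2$. By Lemma \ref{l6}(iii),
\[
\chi_j(f;u)=\kappa_j\bigl(\zeta_{j-1}^r-\zeta_j^r+o(1)\bigr)u^{e}.
\]
On $(0,1/2]$ the density of $\mu_\nu$ is at most $Ct^{-1/2}$, uniformly in $\nu$. Hence, for small $\eta>0$, the range $t\le\eta$ contributes
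\[
O(|h|^{-1/2})+O(\eta^{e+1/2}|h|^e)
\]
to \eqref{Phi}. On the range $t\ge\eta$ we insert the expansion of $\chi_j$. Letting $\eta\to0$ gives (i) with $\beta_r(\nu)=\int t^e\,d\mu_\nu$.

For (ii) put $r_0=0$. Up to a nonzero continuous factor, $C(\nu)$ equals
\[
\det\bigl(\zeta_{j-1}^{r_i}-\zeta_j^{r_i}\bigr)_{1\le j,i\le k}=\pm\det\bigl(\zeta_j^{r_i}\bigr)_{0\le j,i\le k}.
\]
In a suitable order, $\zeta_0,\dots,\zeta_k$ are consecutive powers of $\zeta$. So the last determinant is a nonzero multiple of the Vandermonde determinant of the distinct numbers $\zeta^{r_0},\dots,\zeta^{r_k}$.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

The divisors in our reduction are
\[
W_k=\Lambda_k(1,x,\dots,x^{k-1}),\qquad 0\le k\le m.
\]
To control them at the endpoints of the cuts we need a larger family. For $0\le k\le l\le m-1$ put
\[
\rho_{k,l}=\prod_{j=k+2}^{l+1}(x-a_j),\qquad
W_{k,l}=\Lambda_k\bigl(\rho_{k,l},\,x\rho_{k,l},\,\dots,\,x^{k-1}\rho_{k,l}\bigr).
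\]
Thus $W_{k,k}=W_k$ and $W_{0,l}=1$. Since $\deg\rho_{k,l}=l-k$, Lemma \ref{l10}(ii) applies to each $W_{k,l}$. It also applies to the entire function $W_m$, with exponent zero. Hence $W_m$ is a nonzero constant for every $\nu$.

\begin{proposition}\label{p11}
Let $\nu\in[0,1/2]$ and $1\le k\le l\le m-1$.
\begin{itemize}
\item[(a)] $W_{k,l}$ has no zeros in $\C\setminus\Delta_{k+1}$.
\item[(b)] Write $W_{k,l}=S+\tau T$ as in Corollary \ref{c9}. Then $W_{k,l}^+\ne0$ on $\Delta_{k+1}\setminus\{c_{k+1}\}$, and $T(c_{k+1})\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the set of $\nu\in[0,1/2]$ for which (a) holds for all pairs $(k,l)$.

\smallskip
\emph{Step 1. Statement {\rm(b)} holds for $\nu\in\mathcal N$.}
Fix $(k,l)$ and put
\[
\mathbf f=(\rho_{k-1,l},\,x\rho_{k-1,l},\,\dots,\,x^{k-2}\rho_{k-1,l}),\qquad u=\rho_{k,l},\qquad
v=\begin{cases}\rho_{k+1,l},&k<l,\\ x^k,&k=l.\end{cases}
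\]
Since $\rho_{k-1,l}=(x-a_{k+1})\rho_{k,l}$, the polynomials $(\mathbf f,u)$ span the same space as those defining $W_{k,l}$. Similarly $(\mathbf f,u,v)$ span the space defining $W_{k+1,l}$ if $k<l$, and that defining $W_{k+1}$ if $k=l$. So the right side of \eqref{syl} is a nonzero constant multiple of $W_{k-1,l}W_{k+1,l}$ or of $W_{k-1,l}W_{k+1}$.

By \eqref{disj} and (a), this product has no zeros on $\Delta_{k+1}$. Therefore the real numbers $S(\mathbf f,u)$ and $T(\mathbf f,u)$ do not vanish together. As $\im\tau^+\ne0$, we get $W_{k,l}^+\ne0$ on $\Delta_{k+1}\setminus\{c_{k+1}\}$.

At $h=c_{k+1}$ the last row of $T$ is, by \eqref{value}, a nonzero multiple of evaluation at $a_{k+1}$. All entries of $\mathbf f$ vanish at $a_{k+1}$, and $u$ does not. Hence $T(\mathbf f,u)$ at $c_{k+1}$ is a nonzero multiple of $W_{k-1,l}(c_{k+1})$, which is not zero.

\smallskip
\emph{Step 2. The set $\mathcal N$ is closed and open in $[0,1/2]$.}
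No $W_{k,l}$ vanishes identically, by Lemma \ref{l10}. So $\mathcal N$ is closed by Hurwitz's theorem.

Suppose that $\nu_i\to\nu\in\mathcal N$ and that $W_{k,l}(h_i,\nu_i)=0$ with $h_i\notin\Delta_{k+1}$. By symmetry we may take $h_i\in\overline\HH$. Lemma \ref{l10} shows that the $h_i$ are bounded, so we may assume $h_i\to h_0$.

If $h_0\notin\Delta_{k+1}$, then $W_{k,l}(h_0,\nu)=0$, contrary to $\nu\in\mathcal N$. If $h_0\in\Delta_{k+1}\setminus\{c_{k+1}\}$, then $W_{k,l}^+(h_0,\nu)=0$, contrary to Step 1. If $h_0=c_{k+1}$, then along the sequence $S$ is bounded, $T$ has a nonzero limit by Step 1, and $|\tau|\to\infty$ by \eqref{tau}. Thus $S+\tau T\ne0$ for large $i$, again a contradiction. Hence $\mathcal N$ is open.

\smallskip
\emph{Step 3. We have $0\in\mathcal N$.}
For $\nu=0$ we have $\Phi_j=\chi_j$. Put
\[
q=\frac{P'}{(m+1)\rho_{k,l}}=\prod_{j=1}^{k+1}(x-a_j)\prod_{j=l+2}^{m}(x-a_j).
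\]
Then $q\in\mathcal Q_r$ with $r=m-l+k>k$. The entries $\psi_j(x^{s}\rho_{k,l})$, $0\le s<k$, are differences of consecutive values of $x^s/((m+1)q(x))$ at $x_0,\dots,x_k$. So their determinant is a nonzero constant times the determinant with rows
\[
\left(1,\ \frac1{q(x_i)},\ \frac{x_i}{q(x_i)},\ \dots,\ \frac{x_i^{k-1}}{q(x_i)}\right),\qquad 0\le i\le k.
\]
Take out the factors $1/q(x_i)$ and use the determinantal formula for divided differences. For non-real $h$ this gives, with a constant $C\ne0$,
\begin{equation}\label{base}
W_{k,l}=C\,\frac{\prod_{j=1}^k\bigl(\sigma_j(h-c_j)\bigr)^{1/2}\prod_{0\le i<i'\le k}(x_i-x_{i'})}{\prod_{i=0}^kq(x_i)}\;q_{[k]}.
\end{equation}

The fraction is bounded away from zero near each point of $\C\setminus\Delta_{k+1}$. Indeed, its denominator is locally bounded, and its numerator tends to zero only at the points $c_j$ with $j\le k$. For each such $j$, the factors $(\sigma_j(h-c_j))^{1/2}$ and $x_{j-1}-x_j$ have a product of exact order $|h-c_j|$. This is compensated by $q(x_{j-1})q(x_j)=O(|h-c_j|)$, since $q(a_j)=0$. By Lemma \ref{l7} and continuity, $W_{k,l}$ has no zeros in $\C\setminus\Delta_{k+1}$.

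\smallskip
Steps 2 and 3 give $\mathcal N=[0,1/2]$, and Step 1 then gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $\nu=1/2$. Put $F=\sum_{r=1}^mp_r(h)x^{r-1}$, and regard it as a polynomial in $x$ whose coefficients depend on $h$. For $1\le k\le m$ define
\begin{equation}\label{G}
G_k=\frac{\Lambda_k(1,x,\dots,x^{k-2},F)}{W_k}
=p_k+\sum_{r>k}p_r\,\frac{\Lambda_k(1,x,\dots,x^{k-2},x^{r-1})}{W_k}.
\end{equation}
By \eqref{JPhi}, the function in the theorem equals $J_0G_1$, and $J_0=\sqrt2\,\pi W_1$ has no zeros in $\C\setminus\Delta_2$. So we have to count the zeros of $G_1$.

Let $k<m$. We check that $G_k$ satisfies \eqref{class} with $\Delta=\Delta_{k+1}$ and $n=n_k$. It is holomorphic in $\C\setminus\Delta_{k+1}$ by Proposition \ref{p11}(a). The $r$th quotient in \eqref{G} is $O(|h|^{(r-k)/(m+1)})$ by Lemma \ref{l10}, and $\deg p_r\le n_k-1$ for $r\ge k$. Hence
\[
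G_k=O\bigl(|h|^{n_k-2/(m+1)}\bigr).
\]
Near the cut, with $\mathbf f=(1,\dots,x^{k-2})$ and $u=x^{k-1}$, we have
\[
G_k=\frac{S(\mathbf f,F)+\tau T(\mathbf f,F)}{S(\mathbf f,u)+\tau T(\mathbf f,u)}.
\]
By Proposition \ref{p11}(b) this is continuous up to the cut, including its endpoint.

Taking imaginary parts and using \eqref{syl}, we obtain
\begin{equation}\label{jump}
\im G_k^+=\frac{W_{k-1}W_{k+1}\,\im\tau^+}{|W_k^+|^2}\;G_{k+1}\qquad\text{on }\Delta_{k+1}\setminus\{c_{k+1}\}.
\end{equation}
The factor in front of $G_{k+1}$ is continuous, and it has no zeros by \eqref{disj}, \eqref{tau} and Proposition \ref{p11}.

Let $s$ be the largest index with $p_s\ne0$. Then $G_s=p_s$ has at most $n_s-1$ zeros. Suppose that $k<s$ and that $G_{k+1}$ has at most $z$ zeros in $\C\setminus\Delta_{k+2}$. This domain contains $\Delta_{k+1}$. So \eqref{jump} and Lemma \ref{l5} show that $G_k$ has at most $n_k+z$ zeros in $\C\setminus\Delta_{k+1}$. By descending induction, $G_1$ has at most $n_1+\dots+n_s-1$ zeros.
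\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Put $d=N-[N/(m+1)]$ and
\[
I_{i,l}(h)=\oint_{\delta(h)}x^iy^{2l+1}\,dx,\qquad i,l\ge0.
\]
Integration by parts removes the terms with $dy$ without changing the weight. The forms $x^iy^{2l}dx$ have zero integral. Hence $I$ is a combination of the $I_{i,l}$ with $i+1+l(m+1)\le N$. We have $I_{i,l}(c_1)=0$ and
\[
I_{i,l}'=(2l+1)\oint_{\delta(h)}x^i\bigl(2h-2P(x)\bigr)^l\,\frac{dx}y.
\]
So $I'$ is a combination of the functions $h^lJ_{r-1}$ with $r\ge1$ and $r+l(m+1)\le N$.

For $s\ge0$, the identity $\oint d(x^sy)=0$ reads
\[
\oint_{\delta(h)}\bigl(2sx^{s-1}(h-P)-x^sP'\bigr)\frac{dx}y=0.
\]
It expresses $(2s+m+1)J_{s+m}$ as $2shJ_{s-1}$ plus a constant combination of the $J_i$ with $i<s+m$. Using it repeatedly we may assume $r\le m$, still with $r+l(m+1)\le N$.

Thus $I'$ has the form considered in Theorem \ref{t2}, with
\[
n_r=\#\{l\ge0:r+l(m+1)\le N\}.
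\]
These numbers are non-increasing in $r$, and their sum is $d$. If $I\not\equiv0$, then $I'$ has at most $d-1$ zeros in $[c_1,c_2)$. Since $I(c_1)=0$, Rolle's theorem shows that
\begin{equation}\label{closed}
I(h)/(h-c_1)\ \text{ has at most }d-1\text{ zeros in }[c_1,c_2).
\end{equation}

To prove sharpness, note that $I_{i,l}^{(l+1)}=(2l+1)!!\,J_i$. Suppose that $m+1$ does not divide $i+1$. Then $\zeta_0^{i+1}\ne\zeta_1^{i+1}$, and Lemma \ref{l10}(i) gives
\begin{equation}\label{growth}
|I_{i,l}(h)|\asymp|h|^{(i+1)/(m+1)+l+1/2}\qquad\text{as }h\to-\infty.
\end{equation}
Hence the $d$ functions $I_{i,0}$ with $i+1\le N$ and $(m+1)\nmid i+1$ are linearly independent. Some nontrivial combination of them vanishes at any $d-1$ prescribed points of $(c_1,c_2)$. These zeros are simple by \eqref{closed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c4}]
(a) The integrals in question are the combinations of the $I_{i,l}$ with $i+2l+1\le n$. Put $\ell=[(n-1)/2]$. For these indices,
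\[
i+1+l(m+1)\le N:=\ell(m+1)+n-2\ell.
\]
Since $1\le n-2\ell\le m$, Theorem \ref{t1} gives $Z\le N-1-\ell=b$.

By \eqref{growth}, the functions $I_{i,l}$ with $i+2l+1\le n$ and $i\le m-1$ are linearly independent. Their number is at least
\[
\sum_{i=0}^{m-1}\left(\left[\frac{n-1-i}2\right]+1\right)=
\begin{cases}b+1-[(m-2)^2/4],&n\text{ odd},\\ b+1-[(m-3)^2/4],&n\text{ even}.\end{cases}
\]
This gives the lower bound.

(b) Let $\mathcal E$ be the set of $i\in\{0,\dots,n\}$ with $(m+1)\nmid i+1$. It has $d=n+1-[(n+1)/(m+1)]$ elements. Comparing degrees, we can write uniquely
\[
f=\sum_{i\in\mathcal E}\alpha_ix^i+\varphi'(P)P',
\]
where $\varphi$ is a polynomial with $\varphi(c_1)=0$.

Choose $r_0>0$ with $c_1+r_0^2/2<c_2$ such that $K$ lies strictly inside $\delta(c_1+r_0^2/2)$. Parametrize the line $x=a_1$ by $y=r$. For small $f$, the full-turn return map $\Pi(r,f)$ is analytic for $|r|\le r_0$, and $\Pi(0,f)=0$.

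Suppose that $\alpha=0$. Put $z=\dot x-\varphi(P(x))$, and define an analytic coordinate $\xi$ on $x>a_2$ by $P=c_1+\xi^2/2$. After a change of time, \eqref{lien} becomes
\[
\dot\xi=z+\varphi(c_1+\xi^2/2),\qquad \dot z=-\xi.
\]
This system is reversible with respect to $\xi\mapsto-\xi$, so $\Pi(r,f)=r$. For general $f$ it follows that
\[
\frac{\Pi(r,f)-r}{r}=\sum_{i\in\mathcal E}\alpha_i\Psi_i(r,f),\qquad
\Psi_i(r,0)=\frac{I_{i,0}(c_1+r^2/2)}{r^2},
\]
with analytic $\Psi_i$. The second formula comes from $\dot H=f(x)y^2$.

Assume that there are $d$ limit cycles in $K$ for a sequence $f\to0$. Then $\alpha\ne0$, and we may assume that $\alpha/|\alpha|\to\bar\alpha$. Each cycle surrounds $(a_1,0)$ and gives two fixed points of $\Pi$, one of each sign. By Hurwitz's theorem, $\sum\bar\alpha_i\Psi_i(r,0)$ has at least $2d$ zeros in $[-r_0,r_0]$. But this function is not identically zero, and by \eqref{closed} with $N=n+1$ it has at most $2d-2$ zeros there. This proves the upper bound.

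The bound is attained by small multiples of a polynomial $f$ whose integral has $d-1$ simple zeros close to the given value of $h$. Theorem \ref{t1} provides such an $f$.
\end{proof}

\section{Comments}

1. The constant signs of the first three derivatives of a ratio of periods, on which \cite{Z} is based, have a counterpart here in every genus and every order. Let $w=J_1/J_0$, which is $G_1$ for $F=x$. In this case $G_2=1$, so $\im w^+$ has constant sign on $\Delta_2$ by \eqref{jump}. Formula \eqref{value} gives $w(c_1)=a_1$ and $w(c_2)=a_2<a_1$. Then \eqref{cauchy} shows that $w^{(k)}<0$ on $(-\infty,c_2)$ for every $k\ge1$.

2. Suppose only that all zeros of $P'$ are real and that the largest one is simple. The annulus may then end at a loop through a cusp or a nilpotent saddle. Such a $P$ is a limit of polynomials satisfying (A), and the integrals converge uniformly near compact subsets of $[c_1,c_2)$. By Hurwitz's theorem, the upper bounds of Theorems \ref{t1} and \ref{t2} remain valid on $(c_1,c_2)$ for all integrals which do not vanish identically.

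3. The position of the center cannot be dropped from Theorem \ref{t2}. For the ovals around any center $(a_j,0)$,
\[
\frac{J_1}{J_0}=a_j-\frac{h-c_j}{P''(a_j)}\sum_{i\ne j}\frac1{a_j-a_i}+O\bigl((h-c_j)^2\bigr).
\]
If $1<j<m$, the critical points can be chosen so that the sum vanishes. Then $J_1-a_jJ_0$ has a multiple zero at $c_j$ or vanishes identically. So the outermost centers are the only ones for which the theorem holds for all $P$ with real simple critical points.

4. Several questions remain open. We have no exact bound for the inner centers, for ovals surrounding several singular points, or for polynomials with non-real critical points. For the ordinary degree and $m\ge4$, Corollary \ref{c4}(a) determines the number of zeros only up to an additive constant depending on $m$. We have also not counted the limit cycles which tend to the homoclinic loop.

\end{document}
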